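\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Mass}{\mathbf{M}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Linear bounds for the genus and area of CMC surfaces]
{Linear bounds for the genus and area of constant mean curvature surfaces in terms of the index}
\author{Claude}
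\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the osculating flags of holomorphic curves as test functions, we bound the genus $\gamma$ of a closed two-sided CMC surface in a Riemannian 3-manifold linearly by its index $I$ and its area, with constants that do not depend on the mean curvature. For orientable surfaces we get $\gamma\le 16I+1$ in nonnegative scalar curvature and $\gamma\le 4I$ in positive Ricci curvature. Both improve recent estimates of Caniato for minimal surfaces. We also show that in a closed 3-manifold with $b_1=0$, the genus and area of a connected embedded surface of constant mean curvature $H>0$ are at most $C(I+1/H)$. Every closed orientable 3-manifold with $b_1>0$ has a metric in which no bound in terms of $I$ and $H$ holds.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Consider a closed connected two-sided surface $\Sigma$ immersed with constant mean curvature (CMC) in a Riemannian 3-manifold $(M,g)$. We choose the unit normal $\nu$ so that the mean curvature vector is $H\nu$ with $H=\tr A\ge0$. The \textit{index} $\ind(\Sigma)$ is the index of the quadratic form
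\[Q(u)=\int_\Sigma|\nabla u|^2-\big(|A|^2+\Ric(\nu,\nu)\big)u^2\]
on $C^\infty(\Sigma)$.\footnote{This is the strong index. Restricting $Q$ to functions of mean zero lowers the index by at most one, so our results also give bounds in terms of the weak index.}
We write $R$ for the scalar curvature of $M$ and $\gamma$ for the genus of $\Sigma$. If $\Sigma$ is not orientable, $\gamma$ is the genus of its orientable double cover.

Building on work of Chodosh, Ketover and Maximo \cite{CKM}, Saturnino \cite{Sat} proved two results on embedded CMC surfaces in a closed 3-manifold. The first bounds the genus in terms of the index and the area. The second bounds both genus and area in terms of the index and a positive lower bound for $H$, provided that $\pi_1(M)$ is finite. He left open whether this hypothesis is needed. For a fixed $H>0$, Bourni, Sharp and Tinaglia \cite{BST} independently obtained such bounds, and they also treated separating surfaces in any closed $M$. These proofs go by compactness and give no rate of growth in the index. Further estimates are due to Meeks and P\'erez \cite{MP} for bounded index and mean curvature, and to Aiex and Hong \cite{AH} for large $H$.

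More is known for minimal surfaces. After the work of Maximo \cite{Max} and Song \cite{Song}, Caniato \cite{Can} recently proved that the genus is bounded linearly by the sum of index and area. For orientable two-sided minimal immersions he showed that
\begin{equation}\label{eq: Caniato}
\gamma\le 8\ind(\Sigma)+1+\frac{7\Lambda}{4\pi}\Area(\Sigma)
\end{equation}
if the sectional curvature of $M$ is at least $-\Lambda\le 0$. In positive Ricci curvature he obtained $\gamma\le8\ind(\Sigma)$, which settles the conjecture of Schoen, Marques and Neves \cite{Nev} for these surfaces. He notes that the best constant there is at least $3$ and asks whether $8$ can be lowered. In closed manifolds with $R>0$ he obtained $\gamma\le C\ind(\Sigma)$, with $C$ depending on the metric. We will show:

\begin{theorem}\label{thm: genus bound}
Let $\Sigma$ be a closed, connected, orientable, two-sided CMC surface immersed in a Riemannian 3-manifold, and let $I\ge1$ be an upper bound for its index. Then
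\begin{align}
\gamma-1+\frac{5}{24\pi}\int_\Sigma\big(H^2+R-\Ric(\nu,\nu)\big)&\le\frac{32}{9}I,\label{eq: Ricci}\\
\gamma-1+\frac{3}{8\pi}\int_\Sigma\big(R+|A|^2+H^2\big)&\le16I.\label{eq: scalar}
\end{align}
In particular, if the sectional curvature of $M$ is at least $-\Lambda$, then
\[\gamma\le\frac{32}{9}I+1+\frac{5}{24\pi}(4\Lambda-H^2)\Area(\Sigma).\]
\end{theorem}

This makes Saturnino's first theorem explicit, and it lowers the coefficients of both the index and the area in \eqref{eq: Caniato}. Under curvature conditions the area term disappears.

\begin{corollary}\label{cor: curvature}
Let $\Sigma$ and $I$ be as in Theorem \ref{thm: genus bound}.
\begin{enumerate}[(i)]
\item If $R\ge R_0$, then $\gamma+\frac3{8\pi}(R_0+\frac32H^2)\Area(\Sigma)\le16I+1$.
\item If $R+\frac32H^2\ge0$ along $\Sigma$, then $\gamma\le16\ind(\Sigma)+1$.
\item If $\Ric\ge0$, then $\gamma\le\frac{32}9\ind(\Sigma)+1$. If $\Ric>0$, then $\gamma\le4\ind(\Sigma)$.
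\end{enumerate}
\end{corollary}

So the best constant in Caniato's question lies between $3$ and $4$, and the constant in positive scalar curvature is universal. When $\Ric\ge0$, the sum of index and nullity is an admissible value of $I$. Hence (i) also proves, for immersions without branch points, the lower bounds for this sum conjectured by Seemungal and Sharp \cite{SS} in closed positively curved manifolds, in $\R^3$ and in flat tori.

For a stable orientable surface, the argument of Schoen and Yau \cite{SY} gives $8\pi(\gamma-1)+\int_\Sigma(R+|A|^2+H^2)\le0$. The next result finds the critical coefficient of the genus once positive index is allowed.

\begin{theorem}\label{thm: sharp}
For every $\tau<6\pi$ there is a constant $C_\tau$, depending only on $\tau$, such that all $\Sigma$ and $I$ as in Theorem \ref{thm: genus bound} satisfy
\begin{equation}\label{eq: sharp}
\tau(\gamma-1)+\int_\Sigma\big(R+|A|^2+H^2\big)\le C_\tau I.
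\end{equation}
There is no such constant for $\tau>6\pi$, even for minimal surfaces of index one. If $\tau<2\pi$, then \eqref{eq: sharp} also holds for non-orientable two-sided surfaces.
\end{theorem}

For embedded surfaces with $H>0$ we can control the area too.

\begin{theorem}\label{thm: area bound}
Let $(M,g)$ be a closed Riemannian 3-manifold. There is a constant $C$, depending only on $(M,g)$, such that every closed, connected, embedded, separating surface $\Sigma\subset M$ of constant mean curvature $H>0$ satisfies
\[\gamma+\Area(\Sigma)+\int_\Sigma|A|^2\le C\Big(\ind(\Sigma)+\frac1H\Big).\]
If $b_1(M)=0$, the assumption that $\Sigma$ separates can be omitted.
\end{theorem}

In orientable $M$ there is a reverse inequality $\ind(\Sigma)\le C(\gamma+(1+H^2)\Area(\Sigma))$ \cite{SS}, so the linear dependence on the index is the right one. Our last theorem answers Saturnino's question for orientable manifolds: his bounds hold for every metric on $M$ exactly when $b_1(M)=0$.

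\begin{theorem}\label{thm: examples}
Let $M$ be a closed connected orientable 3-manifold with $b_1(M)>0$. There are a metric on $M$ and an $H_0>0$ with the following property. For every $H\in(0,H_0)$, there is a sequence of closed connected embedded surfaces in $M$ of constant mean curvature $H$ and index zero whose areas and genera both diverge.
\end{theorem}

Stable minimal surfaces of unbounded area have been known for some time \cite{CM,Dean,CKM}. We do not treat one-sided minimal surfaces, for which see \cite{Can}. We also do not claim that the constants $32/9$ and $16$, or the rate $1/H$, are optimal.

\subsection{Outline of the proofs of the main theorems}
Theorems \ref{thm: genus bound} and \ref{thm: sharp} follow from an inequality for Schr\"odinger operators, Theorem \ref{thm: spectral}. Caniato maps the surface holomorphically to a projective space and balances the associated rank one projections as in \cite{BLY}. He then discards at most $I$ of the resulting test functions. We use his counting argument, but apply it to a weighted sum of the projections onto \emph{all} the osculating spaces of the curve. The first two osculating spaces were used to estimate the first Laplace eigenvalue by Ros \cite{Ros3,RosL} and by Karpukhin and Vinokurov \cite{KV}. With the whole flag we can let the dimension tend to infinity, and the choice of weights becomes a one-dimensional variational problem. The number $6\pi$ comes from the constant $1/4$ in Hardy's inequality.

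For Theorem \ref{thm: area bound}, the total curvature bound in \eqref{eq: sharp} shows that most of the area lies where $\Sigma$ is stable at a fixed scale. This part has a one-sided neighborhood of width comparable to $H$, so its area is $O(1/H)$. Such neighborhoods go back to Meeks and Tinaglia \cite{MT} and were used for area bounds in \cite{BST}. The surfaces of Theorem \ref{thm: examples} come from minimizing area minus $H$ times volume in homology classes that wind many times around a calibrated surface.

\subsection{Outline of the paper}
Section \ref{sec: spectral} contains the spectral inequality. In Section \ref{sec: area} we estimate the area near and away from unstable points, and in Section \ref{sec: minimizers} we construct the minimizers. The main theorems are proved in Section \ref{sec: proofs}. Appendices \ref{app: positive} and \ref{app: balancing} supply two lemmas used in Section \ref{sec: spectral}.

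\section{Index bounds for Schr\"odinger operators}\label{sec: spectral}

In this section $\Sigma$ is any closed connected Riemannian surface and $V\in C^\infty(\Sigma)$. Let $\ind(V)$ be the index of $Q_V(u)=\int_\Sigma|\nabla u|^2-Vu^2$. If $\Sigma$ is orientable, put $\hat\Sigma=\Sigma$ and $\theta=1$. Otherwise let $\hat\Sigma$ be the orientable double cover and put $\theta=1/2$. Let $\gamma$ be the genus of $\hat\Sigma$ and set
\[m=\frac1{4\pi}\int_{\hat\Sigma}V.\]

\begin{theorem}\label{thm: spectral}
Suppose $m>0$ and $\ind(V)\le I$. Then every continuous, piecewise $C^1$, nonincreasing function $a:[0,1]\to[0,\infty)$ satisfies
\begin{equation}\label{eq: spectral}
m\left(\theta\int_0^1a^2\,dt-I\Big(\int_0^1a\,dt\Big)^2\right)\le\int_0^1\big(t+(\gamma-1)t^2\big)a'(t)^2\,dt.
\end{equation}
\end{theorem}

We prove this in \ref{subsec: pf of spectral}. Two choices of $a$ give the estimates we need.

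\begin{corollary}\label{cor: spectral}
Suppose $\ind(V)\le I$ and $I\ge1$, with $m$ of any sign.
\begin{enumerate}[(i)]
\item If $\Sigma$ is orientable and $c\ge3$, then $(1-\frac2c)m\le\frac12(\gamma-1+cI)$.
\item If $b>\frac1{4\theta}$, then $m\le b(\gamma-1)+CI$, where $C$ depends only on $b$ and $\theta$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The right-hand side is at least $1$, so we may assume $m\ge1$. Put $\lambda=cI$, take $a(t)=e^{-\lambda t}$ and multiply \eqref{eq: spectral} by $2\lambda$. The left-hand side becomes
\[m\Big(1-e^{-2\lambda}-\frac{2I}\lambda(1-e^{-\lambda})^2\Big)\ge m\Big(1-\frac2c\Big)+m\Big(\frac2\lambda e^{-\lambda}-e^{-2\lambda}\Big).\]
On the right, the integral over $[0,\infty)$ would give $\frac12(\lambda+\gamma-1)$. Since $\gamma\ge0$, the part over $[1,\infty)$ is at least
\[2\lambda^3\int_1^\infty(t-t^2)e^{-2\lambda t}dt=-\tfrac12(\lambda+1)e^{-2\lambda}.\]
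So the right-hand side is at most $\frac12(\lambda+\gamma-1)+\frac12(\lambda+1)e^{-2\lambda}$. The inequality $e^\lambda\ge\lambda(\lambda+3)/4$ is equivalent to $\frac2\lambda e^{-\lambda}-e^{-2\lambda}\ge\frac12(\lambda+1)e^{-2\lambda}$, and (i) follows.

(ii) The claim is trivial for $m\le0$ once $C\ge b$, so assume $m>0$. For $\delta\in(0,1)$ let $\varphi(t)=\min\{\delta^{-1/2},t^{-1/2}\}-1$ on $[0,1]$, and let $\varphi=0$ on $[1,\infty)$. Put $S_k=\int\varphi^k$ and $D_k=\int t^k\varphi'^2$ for $k=1,2$. Taking $a(t)=\varphi(cIt)$ with $c\ge1$ in \eqref{eq: spectral} gives
\[m\big(\theta S_2-S_1^2/c\big)\le(\gamma-1)D_2+cID_1.\]
We have $D_2=\frac14\log\frac1\delta$, and $S_2=\log\frac1\delta+O(1)$ as $\delta\to0$. Choose $\delta$ small and then $c$ large, so that $b'=D_2/(\theta S_2-S_1^2/c)$ lies in $(0,b]$. Then $m\le b'(\gamma-1)+C'I\le b(\gamma-1)+(C'+b)I$.
\end{proof}

\begin{remark}
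Taking $V$ to be the first nonzero Laplace eigenvalue $\lambda_1$, part (ii) gives $\lambda_1\Area(\Sigma)\le(\pi+o(1))\gamma$ for all metrics on orientable surfaces as $\gamma\to\infty$. The coefficient in \cite{RosL} is $4(3-\sqrt5)\pi$, and $\pi$ is optimal by \cite{HM}.
\end{remark}

\subsection{Osculating flags}\label{subsec: flags}
Orient $\hat\Sigma$ and regard it as a Riemann surface with canonical bundle $\mathcal K$. Fix $n\ge2$ and a holomorphic line bundle $L$ of degree $n+\gamma-1$. By Riemann--Roch, $L$ has $n$ linearly independent holomorphic sections, which we collect in a vector $f=(f_1,\dots,f_n)$. In a local coordinate $z$ and a local trivialization of $L$, set
\[\sigma_j=f\wedge f'\wedge\dots\wedge f^{(j-1)},\qquad 1\le j\le n.\]
This defines a global holomorphic section of $\bigwedge^j\C^n\otimes L_j$, where $L_j=L^j\otimes\mathcal K^{j(j-1)/2}$ has degree
\begin{equation}\label{eq: degree}
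j(n+\gamma-1)+j(j-1)(\gamma-1)=jn+j^2(\gamma-1).
\end{equation}
The Wronskian of linearly independent holomorphic functions does not vanish identically, so each $\sigma_j$ has finitely many zeros. Let $\Pi_j$ be the orthogonal projection of $\C^n$ onto the span $F_j$ of $f,\dots,f^{(j-1)}$. Dividing $\sigma_j$ locally by a power of $z$ shows that $\Pi_j$ extends smoothly across the zeros.

We give Hermitian matrices the norm $|B|^2=\tr B^2$. The next lemma is a form of the classical Pl\"ucker formulas \cite[Chapter 2.4]{GH}.

\begin{lemma}\label{lemma: energy}
For $1\le i<j\le n-1$ we have $\langle d\Pi_i,d\Pi_j\rangle=0$ pointwise. For $1\le j\le n-1$,
\[\int_{\hat\Sigma}|d\Pi_j|^2\le4\pi\big(jn+j^2(\gamma-1)\big).\]
\end{lemma}

\begin{proof}
By conformal invariance we may compute in the flat metric of the coordinate $z$. Away from the zeros of $\sigma_n$, the Gram--Schmidt process gives a unitary frame $e_1,\dots,e_n$ and positive functions $h_j$ with $f^{(j-1)}-h_je_j\in F_{j-1}$. If $v$ is a local section of $F_j$, differentiating $\Pi_jv=v$ gives $(d\Pi_j)v=(\Id-\Pi_j)dv$. This vanishes for $v=f,\dots,f^{(j-2)}$ and equals $h_{j+1}e_{j+1}dz$ for $v=f^{(j-1)}$. The derivative of $\Pi_j$ is Hermitian and exchanges $F_j$ and $F_j^\perp$, so
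\[d\Pi_j=\frac{h_{j+1}}{h_j}\big(e_{j+1}e_j^*\,dz+e_je_{j+1}^*\,d\bar z\big).\]
This proves the orthogonality and shows that $|d\Pi_j|^2=4h_{j+1}^2/h_j^2$.

Now $|\sigma_j|=h_1\cdots h_j$, and the component $\sigma_j'^\perp$ of $\sigma_j'=f\wedge\dots\wedge f^{(j-2)}\wedge f^{(j)}$ orthogonal to $\sigma_j$ has norm $h_1\cdots h_{j-1}h_{j+1}$. Therefore
\[\Delta\log|\sigma_j|=2\frac{|\sigma_j'^\perp|^2}{|\sigma_j|^2}=\frac12|d\Pi_j|^2.\]
By the Poincar\'e--Lelong formula, the integral of the left-hand side away from the zeros is $2\pi(\deg L_j-z_j)$, where $z_j\ge0$ counts the zeros of $\sigma_j$. We conclude by \eqref{eq: degree}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: spectral}}\label{subsec: pf of spectral}
By Lemma \ref{lemma: positive} in Appendix \ref{app: positive}, we may assume $V>0$. Let $a_j=a(j/n)$ and $b_j=a_j-a_{j+1}\ge0$, and define
\[\Psi=a_n\Id+\sum_{j=1}^{n-1}b_j\Pi_j.\]
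At every point of $\hat\Sigma$ this is a positive semidefinite matrix with eigenvalues $a_1,\dots,a_n$. Put $s=\sum a_j$. By Lemma \ref{lemma: balancing} in Appendix \ref{app: balancing}, after replacing $f$ by $Tf$ for a suitable $T\in SL(n,\C)$, the matrix $\int V\Psi$ is a multiple of the identity. Taking traces,
\[\int_{\hat\Sigma}V\Psi=\frac{4\pi ms}{n}\Id.\]
For Hermitian $B$, the Cauchy--Schwarz inequality applied to $\Psi^{1/2}$ and $B\Psi^{1/2}$ gives $(\tr B\Psi)^2\le s\tr(B^2\Psi)$. Hence
\begin{equation}\label{eq: one direction}
\int_{\hat\Sigma}V(\tr B\Psi)^2\le\frac{4\pi ms^2}{n}|B|^2.
\end{equation}

Let $\iota$ be the deck involution of $\hat\Sigma\to\Sigma$, or the identity if $\Sigma$ is orientable. The map $\Phi=\frac12(\Psi+\Psi\circ\iota)$ descends to $\Sigma$. By convexity, its energy is at most that of $\Psi$ and it also satisfies \eqref{eq: one direction}. Two positive semidefinite matrices have nonnegative inner product, so $|\Phi|^2\ge\theta\sum a_j^2$.

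The rest is the counting argument of \cite{Can}. Consider the Hermitian matrices $B$ for which $\tr B\Phi$ is $L^2$-orthogonal to all negative eigenfunctions of $-\Delta-V$ on $\Sigma$. They form a subspace of codimension at most $I$, on which $Q_V(\tr B\Phi)\ge0$. Extend an orthonormal basis of this subspace to an orthonormal basis $\{B_k\}$ of all Hermitian matrices, and let $u_k=\tr B_k\Phi$. Using \eqref{eq: one direction} for the added elements, we get
\[\int_{\hat\Sigma}|d\Phi|^2-V|\Phi|^2=\sum_k\int_{\hat\Sigma}|\nabla u_k|^2-Vu_k^2\ge-I\,\frac{4\pi ms^2}{n}.\]
We bound the energy by Lemma \ref{lemma: energy} and divide by $4\pi n$ to obtain
\[m\left(\frac\theta n\sum_{j=1}^na_j^2-I\Big(\frac1n\sum_{j=1}^na_j\Big)^2\right)\le\frac1n\sum_{j=1}^{n-1}\Big(\frac jn+(\gamma-1)\frac{j^2}{n^2}\Big)(nb_j)^2.\]
Letting $n\to\infty$ gives \eqref{eq: spectral}. \qed

\section{Area near and away from unstable points}\label{sec: area}

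Let $\Sigma$ be a closed two-sided CMC surface in a closed 3-manifold $(M,g)$, with Gauss curvature $K$, and put $K_-=\max\{-K,0\}$. For $r>0$, let $G_r$ be the closed set of points $x\in\Sigma$ such that $Q\ge0$ on functions with compact support in the intrinsic ball $B_\Sigma(x,r)$.

\subsection{Near unstable points}
The following is a variant of the classical area comparison of Fiala and Hartman.

\begin{lemma}\label{lemma: unstable area}
$\Area(\Sigma\setminus G_r)\le4\pi r^2\ind(\Sigma)+2r^2\int_\Sigma K_-$.
\end{lemma}

\begin{proof}
Let $P$ be a maximal subset of $\Sigma\setminus G_r$ whose points are at mutual distance at least $2r$. The balls $B_\Sigma(p,r)$ with $p\in P$ are disjoint and unstable, so $|P|\le\ind(\Sigma)$. By maximality, the $2r$-neighborhood $W$ of $P$ contains $\Sigma\setminus G_r$.

Follow each unit speed geodesic leaving $P$ up to the last time $l\le2r$ at which it realizes the distance to $P$. These segments partition $W$ up to a null set. Along each of them the area density $J\ge0$ of polar coordinates solves $J''=-KJ$ with $J(0)=0$ and $J'(0)=1$. Hence $J(t)\le t(1+\int_0^lK_-J)$, and so
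\[\int_0^lJ\le2r^2\Big(1+\int_0^lK_-J\Big).\]
Integrate over the initial directions and sum over $P$.
\end{proof}

\subsection{Away from unstable points}
We will use the estimate of Rosenberg, Souam and Toubiana \cite[Main Theorem]{RST}. It says that a two-sided CMC surface $S$ of index zero, immersed in a complete 3-manifold with absolute sectional curvature at most $\Lambda$, satisfies
\[|A|(p)\min\{\dist_S(p,\partial S),\Lambda^{-1/2}\}\le C\]
with a universal constant $C$.

\begin{lemma}\label{lemma: stable area}
Given $r,H_1>0$, there is a constant $C$ depending only on $(M,g)$, $r$ and $H_1$ such that, if $\Sigma$ is connected, embedded and separating and $0<H\le H_1$, then $\Area(G_r)\le C/H$.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $(M,g)$, $r$ and $H_1$. Let $\Omega$ be the component of $M\setminus\Sigma$ into which $\nu$ points, and fix $x\in G_r$.

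By the curvature estimate, $|A|\le C$ on $B_\Sigma(x,r/2)$. So there is a uniform $\rho>0$ such that $B_M(x,3\rho)$ lies in a tubular neighborhood of a disk $D\subset\Sigma$ around $x$, on which the signed distance $d$ to $D$ is smooth with $|\Hess d|\le C$. Other parts of $\Sigma$ may enter this neighborhood. We choose the sign so that $\nabla d=\nu$ on $D$. Then $\Delta d=-H$ on $D$, and the Riccati equation gives $\Delta d\le-H+Cd$ where $d\ge0$. We take $\rho$ small enough that $q=\rho^{-2}\dist_M(x,\cdot)^2$ is smooth on $B_M(x,3\rho)$, with first and second derivatives bounded by $C$. For a small $\epsilon>0$ set
\[\psi=d+\epsilon Hq,\qquad O=\{y\in B_M(x,\rho):d(y)>0,\ \psi(y)<\epsilon H\}.\]

We claim that $O\cap\Sigma=\emptyset$ if $\epsilon$ is a sufficiently small constant. Suppose not. The set $\Sigma\cap\overline{B_M(x,\rho)}\cap\{d>0\}$ is compact, because $\Sigma$ is embedded and $D$ is open in $\Sigma$. Let $y$ minimize $\psi$ on this set. Then $\psi(y)<\epsilon H$, so $q(y)<1$ and $y$ is a local minimum of $\psi|_\Sigma$.

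Since $|\nabla\psi-\nabla d|\le C\epsilon H\le1/2$, the function $\psi$ strictly decreases along the normal segment from $y$ down to $D$. The interior of this segment therefore stays in $O$ and misses $\Sigma$. It lies in $\Omega$ near $D$, hence all along. As $\nabla\psi(y)$ is normal to $\Sigma$ and $\langle\nabla\psi,\nabla d\rangle>0$, we conclude that $\nu(y)=-\nabla\psi/|\nabla\psi|$. In particular $|\nu(y)+\nabla d|\le C\epsilon H$. Because $\Hess d(\nabla d,\cdot)=0$, this gives $|\Hess d(\nu,\nu)|\le C\epsilon H$ at $y$. Using $d(y)<\epsilon H$, we find at $y$ that
\begin{align*}
0\le\Delta_\Sigma\psi&=\Delta d-\Hess d(\nu,\nu)+\epsilon H\tr_{T\Sigma}\Hess q+H\langle\nu,\nabla\psi\rangle\\
&\le-H+C\epsilon H.
\end{align*}
This is absurd for small $\epsilon$, and the claim follows.

Now let $0<t\le cH$ and $z=\exp_x(t\nu)$. On $B_M(z,t)$ we have $0<d<2t$ and $q<4t^2/\rho^2$. So if $c>0$ is a small enough constant, this ball lies in $O$, and thus $\dist_M(z,\Sigma)=t$. In other words, the normal geodesics leaving $G_r$ minimize the distance to $\Sigma$ up to time $cH$, so two of them cannot meet earlier. Hence $(x,t)\mapsto\exp_x(t\nu)$ is injective on $G_r\times(0,cH)$. After decreasing $c$, its Jacobian is at least $1/2$ there. Therefore $\frac12cH\Area(G_r)\le\Vol(M)$.
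\end{proof}

\section{Minimizers in manifolds with positive first Betti number}\label{sec: minimizers}

In this section $M$ is closed, connected and oriented, and $b_1(M)>0$.

\subsection{The metric}\label{subsec: metric}
Choose a closed connected oriented non-separating surface $S\subset M$ and an embedded loop crossing it once. Attach a small trivial loop to this loop, and let $T$ be the boundary of a regular neighborhood of the resulting graph. Then $T$ is a separating surface of genus two, and it contains a loop $\ell$ with intersection numbers $S\cdot\ell=1$ and $T\cdot\ell=0$. Remove a small open ball from each side of $T$, away from $S$, and call the result $U$.

Fix a collar $T\times[-3,3]$ in the interior of $U$, with coordinate $t$, and write $Z_s=\{|t|\le s\}$. Let $g_T$ be a hyperbolic metric on $T$, with area form $\alpha$ oriented so that $dt\wedge\alpha>0$. An arc joining the two boundary spheres crosses $T$ algebraically once, so $[T]\ne0$ in $H_2(U;\R)$. Hence there is a closed 2-form $\omega$ on $U$ with $\int_T\omega=\int_T\alpha=4\pi$. After subtracting an exact form, we may assume $\omega=\alpha$ on $Z_2$.

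Start with a metric on $U$ that equals the hyperbolic metric $dt^2+\cosh^2t\,g_T$ on $Z_2$. We also require that each boundary sphere have a collar, disjoint from $Z_3$, isometric to the Euclidean shell $\{1\le|x|\le2\}$, with $\partial U$ as the outer sphere. Multiply this metric by a conformal factor that is at least $1$, equals $1$ on $Z_{3/2}$, and is a large constant outside $Z_2$. Extend the result to a metric $g$ on $M$. The boundary collars are now shells $\{r_0\le|x|\le2r_0\}$. Since $\cosh^{-2}(1/2)<4/5$, a large enough constant ensures that
\[|\omega|\le1\text{ on }U,\qquad|\omega|\le\tfrac45\text{ on }U\setminus Z_{1/2}.\]

As $H^3(U;\R)=0$, the volume form of $g$ equals $d\beta$ on $U$ for some 2-form $\beta$. Put $v(t)=\int_0^t\cosh^2$. On $Z_{3/2}$ the form $\beta-v\alpha$ is closed. So after subtracting a multiple of $\omega$ and an exact form, we may assume $\beta=v\alpha$ on $Z_1$.

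For small $H>0$, the function $\cosh^2t-Hv(t)$ attains its minimum $c_H\in(0,1]$ at the point $t_H$ where $2\tanh t_H=H$. As $H\to0$ we have $c_H\to1$ and $t_H\to0$. Define
\[\omega_H=c_H\omega+H\beta,\]
which equals $(c_H+Hv)\alpha$ on $Z_1$. We can then fix $H_0\le\min\{1,\frac1{2r_0}\}$ so that, for all $H\in(0,H_0)$, we have $H|\beta|\le1/2$ and
\begin{equation}\label{eq: calibration}
|\omega_H|\le1\text{ on }U,\qquad|\omega_H|\le\tfrac9{10}\text{ on }U\setminus Z_{1/2},
\end{equation}
and $\omega_H$ restricts to the area form on $T_H=\{t=t_H\}$.

\subsection{The minimizers}
Fix $H\in(0,H_0)$. For an integral 2-cycle $\Gamma$ supported in $U$, with mass $\Mass(\Gamma)$, let
\[\E(\Gamma)=\Mass(\Gamma)-\Gamma(\omega_H).\]
This functional is nonnegative and subadditive, and $\E(T_H)=0$.

\begin{proposition}\label{prop: minimizers}
For each $k\ge1$, $\E$ has a minimizer $\Gamma_k$ in the class $[S]+k[T]\in H_2(U;\Z)$. It has the form $\Gamma_k=\sum n_i\Sigma_i$, where the $n_i$ are positive integers and the $\Sigma_i$ are disjoint closed connected embedded surfaces of constant mean curvature $H$ and index zero. No $\Sigma_i$ is contained in $Z_1$.
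\end{proposition}

\begin{proof}
On a fixed homology class, $\E$ differs by a constant from $\Mass(\Gamma)-H\Gamma(\beta)\ge\frac12\Mass(\Gamma)$. So a minimizer $\Gamma=\Gamma_k$ exists by the Federer--Fleming compactness theorem and the lower semicontinuity of mass.

We first show that $\Gamma$ avoids $\partial U$. Let $p$ be the radial projection onto $\{|x|=r_0\}$ in the two shells, and the identity elsewhere. The homotopy formula gives $\Gamma-p_\#\Gamma=\partial Y$ with $\Mass(Y)\le\int_{\{|x|>r_0\}}(|x|-r_0)\,d\|\Gamma\|$. Hence
\[\E(p_\#\Gamma)-\E(\Gamma)\le\int_{\{|x|>r_0\}}\Big(\frac{r_0^2}{|x|^2}-1+H(|x|-r_0)\Big)d\|\Gamma\|.\]
The integrand is negative because $H<\frac1{2r_0}$. So $\Gamma$ has no mass in $\{|x|>r_0\}$.

In a small ball, $\Gamma$ is the sum of the boundaries of nested sets of finite perimeter, and its mass is the sum of their perimeters \cite[Theorem 27.6]{Sim}. Each of these sets therefore minimizes perimeter minus $H$ times volume under compact perturbations. In dimension three such a minimizer has smooth boundary (see \cite{Mor}), with constant mean curvature $H$ and inward pointing mean curvature vector. By the strong maximum principle, components of these nested boundaries are equal or disjoint. By the monotonicity formula, only finitely many meet a smaller ball. This gives the decomposition $\Gamma=\sum n_i\Sigma_i$.

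Since $\E(\Gamma)=\sum n_i\E(\Sigma_i)$ and $\E$ is subadditive, each $\Sigma_i$ minimizes $\E$ in its own homology class. The second variation of $\E$ at $\Sigma_i$ is $Q$, so $\Sigma_i$ has index zero. Also $[\Sigma_i]\ne0$ in $H_2(U;\Z)$, for otherwise $\E(\Sigma_i)\ge\frac12\Area(\Sigma_i)>\E(0)$.

Suppose finally that $\Sigma_i\subset Z_1$. Its projection to $T$ then has nonzero degree, so it is surjective on first rational homology. Thus $\Sigma_i$ carries a 1-cycle homologous in $Z_1$ to $j\ell$ for some integer $j\ne0$. Pushing this cycle slightly along the normal of $\Sigma_i$ makes it disjoint from the support of $\Gamma$. But its intersection number with $\Gamma$ is $j([S]+k[T])\cdot\ell=j$, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec: proofs}

We apply Section \ref{sec: spectral} to $V=|A|^2+\Ric(\nu,\nu)$. By the Gauss equation,
\[V=\tfrac12(R+|A|^2+H^2)-K=H^2+R-\Ric(\nu,\nu)-2K.\]
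Put $X=\int_{\hat\Sigma}(R+|A|^2+H^2)$ and $Y=\int_{\hat\Sigma}(H^2+R-\Ric(\nu,\nu))$. The Gauss--Bonnet theorem gives
\begin{equation}\label{eq: Gauss}
m=\gamma-1+\frac X{8\pi}=2(\gamma-1)+\frac Y{4\pi}.
\end{equation}

\subsection{Proof of Theorem \ref{thm: genus bound} and Corollary \ref{cor: curvature}}
Corollary \ref{cor: spectral}(i), with $c=16/3$ and with $c=8$, reads
\[\tfrac58m\le\tfrac12(\gamma-1)+\tfrac83I,\qquad\tfrac34m\le\tfrac12(\gamma-1)+4I.\]
Substituting \eqref{eq: Gauss} gives \eqref{eq: Ricci} and \eqref{eq: scalar} respectively. For an orthonormal tangent frame $e_1,e_2$ we have $R-\Ric(\nu,\nu)=\Ric(e_1,e_1)+\Ric(e_2,e_2)$. This is at least $-4\Lambda$ when the sectional curvature is at least $-\Lambda$, which proves the last claim of the theorem.

For the corollary, recall that $|A|^2\ge H^2/2$, so (i) follows from \eqref{eq: scalar}. We have $X\ge0$ in (ii) and $Y\ge0$ in (iii). If $\ind(\Sigma)\ge1$, we take $I=\ind(\Sigma)$ in the theorem. If $\ind(\Sigma)=0$, then $Q(1)\ge0$ gives $m\le0$, and $\gamma\le1$ by \eqref{eq: Gauss}. Finally, $\Ric>0$ forces $\ind(\Sigma)\ge1$, so the integer $\gamma$ is strictly less than $4\ind(\Sigma)+1$. \qed

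\subsection{Proof of Theorem \ref{thm: sharp}}
Corollary \ref{cor: spectral}(ii) and \eqref{eq: Gauss} give
\[8\pi(1-b)(\gamma-1)+X\le8\pi CI\qquad\text{for all }b>\frac1{4\theta}.\]
Since $\int_\Sigma(R+|A|^2+H^2)=\theta X$, this is \eqref{eq: sharp} with $\tau=8\pi\theta(1-b)$. These values cover all $\tau<6\pi$ when $\theta=1$, and all $\tau<2\pi$ when $\theta=1/2$.

Now let $\tau>6\pi$, and choose $w\in(0,1/4)$ with $8\pi(1-w)<\tau$. Hide and Magee \cite{HM} proved that there are closed orientable hyperbolic surfaces $(\Sigma_k,g_k)$ with genus $\gamma_k\to\infty$ and $\lambda_1(\Sigma_k)\to1/4$. Give $\Sigma_k\times S^1$ the metric $h(t)^2g_k+dt^2$, where $h>0$, $h(0)=1$, $h'(0)=0$ and $h''(0)=-w/2$. The slice $t=0$ is totally geodesic and has $V=w$, so its index is one for large $k$. By \eqref{eq: Gauss}, $X=-8\pi(1-w)(\gamma_k-1)$. Hence the left-hand side of \eqref{eq: sharp} diverges. \qed

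\subsection{Proof of Theorem \ref{thm: area bound}}
Here constants depend only on $(M,g)$. Theorem \ref{thm: sharp} with $\tau=\pi$ gives
\begin{equation}\label{eq: total}
\pi\gamma+\int_\Sigma\big(R+|A|^2+H^2\big)\le C(\ind(\Sigma)+1),
\end{equation}
whether or not $\Sigma$ is orientable. Fix $H_1>0$ with $H_1^2\ge1+\max|R|$ and $H_1^2>2\max|\Ric|$.

\vspace{5pt}
\textbf{Case 1:} $H\ge H_1$.\\
Then $V>0$, so $\ind(\Sigma)\ge1$. Since $R+H^2\ge1$, the estimate follows from \eqref{eq: total}.

\vspace{5pt}
\textbf{Case 2:} $0<H<H_1$.\\
By the Gauss equation, $K_-\le\frac12|A|^2+C$. So \eqref{eq: total} implies
\[\int_\Sigma K_-\le C_1\big(\ind(\Sigma)+1+\Area(\Sigma)\big).\]
Fix $r$ with $2r^2C_1=1/2$. Lemmas \ref{lemma: unstable area} and \ref{lemma: stable area} give
\[\Area(\Sigma)\le\frac CH+C(\ind(\Sigma)+1)+\frac12\Area(\Sigma).\]
As $1\le H_1/H$, we get $\Area(\Sigma)\le C(\ind(\Sigma)+1/H)$. Then \eqref{eq: total} bounds $\gamma$ and $\int_\Sigma|A|^2$ in the same way.

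\vspace{5pt}
For the last assertion, a closed connected two-sided embedded surface that does not separate is crossed exactly once by some loop. It therefore defines a nonzero class in $H^1(M;\R)$, which is impossible if $b_1(M)=0$. \qed

\subsection{Proof of Theorem \ref{thm: examples}}
Take $g$ and $H_0$ from \ref{subsec: metric}. Fix $H\in(0,H_0)$ and let $\Gamma_k=\sum n_i\Sigma_i$ be given by Proposition \ref{prop: minimizers}. Comparison with $S+kT_H$ shows that $\E(\Gamma_k)\le\E(S)$. So by \eqref{eq: calibration},
\begin{equation}\label{eq: outside}
\sum_in_i\Area(\Sigma_i\setminus Z_{1/2})\le10\,\E(S).
\end{equation}
Each $\Sigma_i$ has a point outside $Z_1$, and the ball of radius $1/2$ about that point misses $Z_{1/2}$. The monotonicity formula then gives $\Area(\Sigma_i\setminus Z_{1/2})\ge a_0$, with $a_0>0$ independent of $i$ and $k$. Hence $\sum n_i$ is bounded independently of $k$. On the other hand,
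\[\sum_in_i\Area(\Sigma_i)\ge\Gamma_k(\omega)=\int_S\omega+4\pi k.\]
So if $\Sigma^k$ is a component of $\Gamma_k$ of largest area, then $\Area(\Sigma^k)\to\infty$.

Since $\det A\le H^2/4\le1/4$, the Gauss curvature of $\Sigma^k$ is bounded above by a constant everywhere, and by $-3/4$ in the hyperbolic region $Z_{1/2}$. By \eqref{eq: outside} and the Gauss--Bonnet theorem,
\[2\pi\chi(\Sigma^k)\le-\tfrac34\Area(\Sigma^k)+C\]
with $C$ independent of $k$. Thus the genus of $\Sigma^k$ diverges as well. \qed

\appendix

\section{Reduction to positive potentials}\label{app: positive}

Grigor'yan, Nadirashvili and Sire \cite{GNS} showed, through an extremal problem, that lower bounds for $\ind(V)$ in terms of $\int V$ reduce to the case of nonnegative potentials. We give a direct proof of the version we need.

\begin{lemma}\label{lemma: positive}
Let $\Sigma$ be a closed connected Riemannian surface, and let $V\in C^\infty(\Sigma)$ satisfy $\int_\Sigma V>0$. There are smooth functions $V_\epsilon>0$ with $\ind(V_\epsilon)\le\ind(V)$ and $\int_\Sigma V_\epsilon\to\int_\Sigma V$ as $\epsilon\to0$.
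\end{lemma}

\begin{proof}
Let $\bar V>0$ be the average of $V$, let $\kappa=\max V$, and solve $-\Delta w_0=V-\bar V$. For large $c$, the functions $w_0-c$ and $w_0+c$ are a subsolution and a supersolution of
\[-\Delta w+e^{w/\epsilon}=V.\]
So this equation has a smooth solution $w$. The function $W=e^{w/\epsilon}$ satisfies $\int W=\int V$, and $W\le\kappa$ by the maximum principle. Put $\phi=(W/\kappa)^\epsilon=\kappa^{-\epsilon}e^w\le1$ and $V_\epsilon=\phi^2W$. Since $V+\Delta\phi/\phi=W+|\nabla w|^2$, integration by parts gives
\[Q_V(\phi u)=\int_\Sigma\phi^2|\nabla u|^2-\phi^2\big(W+|\nabla w|^2\big)u^2\le Q_{V_\epsilon}(u)\]
for all $u$. Hence $\ind(V_\epsilon)\le\ind(V)$. Finally, Jensen's inequality gives
\[\int_\Sigma V\ge\int_\Sigma V_\epsilon=\kappa\int_\Sigma(W/\kappa)^{1+2\epsilon}\ge(\bar V/\kappa)^{2\epsilon}\int_\Sigma V.\qedhere\]
\end{proof}

\section{Balancing osculating flags}\label{app: balancing}

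We keep the notation of \ref{subsec: flags}. For $T\in SL(n,\C)$, let $\Pi_j^T$ be the projections associated with $Tf$. When only $b_1$ is nonzero, the lemma below is the balancing used in \cite{BLY,Can}.

\begin{lemma}\label{lemma: balancing}
Let $\mu$ be a smooth positive area form on $\hat\Sigma$ and let $b_1,\dots,b_{n-1}\ge0$. There is a $T\in SL(n,\C)$ such that $\int_{\hat\Sigma}\sum_jb_j\Pi_j^T\,d\mu$ is a multiple of the identity.
\end{lemma}

\begin{proof}
We may assume that some $b_j$ is positive and that $\mu$ has total mass one. Fix Hermitian metrics on the bundles $L_j$, let $T$ act on $\bigwedge^j\C^n$ in the usual way, and define the smooth function
\[\mathcal F(T)=\sum_{j=1}^{n-1}b_j\int_{\hat\Sigma}\log|T\sigma_j|\,d\mu.\]
For a traceless Hermitian matrix $B$,
\[\frac d{ds}\Big|_{s=0}\log|e^{sB}T\sigma_j|=\tr(B\Pi_j^T).\]
So any minimum point of $\mathcal F$ has the required property. It suffices to show that $\mathcal F(T)\to\infty$ as $\|T\|\to\infty$.

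Write $T=U_1DU$, where $U_1$ and $U$ are unitary and $D$ is diagonal with entries $\delta_1\ge\dots\ge\delta_n>0$ of product one. Then
\[|T\sigma_j|\ge\delta_1\cdots\delta_j\,|W_{j,U}|,\]
where $W_{j,U}\in H^0(L_j)$ is the Wronskian of the first $j$ components of $Uf$. These components are linearly independent, so $W_{j,U}\not\equiv0$. By compactness of the unitary group, $\max|W_{j,U}|$ has a positive lower bound independent of $U$. The Poincar\'e--Lelong formula gives $\Delta\log|W_{j,U}|\ge-C$ in the sense of distributions, for the conformal metric with area form $\mu$. The Green function of this metric is bounded below, so Green's representation formula yields
\[\int_{\hat\Sigma}\log|W_{j,U}|\,d\mu\ge\max\log|W_{j,U}|-C\ge-C',\]
with constants independent of $U$.

Finally, $j\mapsto\log(\delta_1\cdots\delta_j)$ is concave and vanishes at $j=n$. So for $1\le j\le n-1$ it is at least $\frac{1}{n-1}\log\delta_1$. As $\delta_1=\|T\|$, we conclude that $\mathcal F(T)\ge c\log\|T\|-C$ for some $c>0$.
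\end{proof}

\end{document}
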